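\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{growth}{Growth}
\newtheorem*{degrees}{Degrees}
\newtheorem*{deformation}{Deformation}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\CT}{CT}

\title{The growth rate of multisymmetric coinvariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R(n,m)$ be the quotient of the complex polynomial ring in $m$ sets of $n$ variables by the multisymmetric functions without constant term. Its dimension is $n!$ for $m=1$ and $(n+1)^{n-1}$ for $m=2$. For $m=3$, computations of Haiman suggested the dimension $2^n(n+1)^{n-2}$, with alternating part counted by the intervals of the Tamari lattice. We prove that both predictions have the wrong exponential growth rate: for some $\delta>0$ and all large $n$, the true dimensions are at least $(1+\delta)^n$ times the predicted ones. The main step holds for every $m\ge2$. It shows that all but a stretched exponentially small fraction of $R(n,m)$ has degree at least $n^{1+1/m-\varepsilon}$ in each set of variables.
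\end{abstract}

\maketitle

\section*{Introduction}

Fix positive integers $n,m$ and put $A(n,m):=\CC[x_i(j):1\le i\le m,\ 1\le j\le n]$. We call $x_i(1),\dots,x_i(n)$ the $i$-th \emph{set of variables}. The group $S_n$ permutes the index $j$, and its invariants are the multisymmetric functions. As in \cite{V}, let $A(m)^+$ be the space of polynomials in $m$ variables without constant term. For $f\in A(m)^+$ put
\begin{equation}
f(j):=f(x_1(j),\dots,x_m(j)),\qquad e_1(f):=f(1)+\dots+f(n).
\end{equation}
The $e_1(f)$ generate the ring of multisymmetric functions (see \cite{W} and \cite[Theorem 1.14]{V}), and \cite{V} describes their relations. We study $A(n,m)$ as a module over this ring. Its least number of generators is the dimension of the ring of \emph{coinvariants}
\begin{equation}
R(n,m):=A(n,m)/I,\qquad I:=\bigl(e_1(f):f\in A(m)^+\bigr).
\end{equation}
We write $V^-$ for the alternating part of an $S_n$-module $V$. Thus $\dim R(n,m)^-$ is the least number of generators of the module of alternating polynomials.

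For $m=1$ these two dimensions are $n!$ and $1$. For $m=2$ they are $(n+1)^{n-1}$ and the $n$-th Catalan number, by a theorem of Haiman \cite{H3}. For $m=3$, Haiman \cite[Fact 2.8.1]{H1} observed that for small $n$ they are
\begin{equation}\label{haiman}
h_n:=2^n(n+1)^{n-2},\qquad h_n^-:=\frac{2}{n(n+1)}\binom{4n+1}{n-1}.
\end{equation}
The number $h_n^-$ counts the intervals of the Tamari lattice \cite{C}, and $h_n$ counts the labelled intervals \cite{BCP}. Loktev \cite{L} and Bergeron and Pr\'eville-Ratelle \cite{BP} refined \eqref{haiman} to conjectural character formulas, which have motivated much work on Tamari lattices; see \cite{St} for a recent account. Ercan has computed the character of $R(n,m)$ in degrees up to about $n/2$ \cite{E1}. He has also given counterexamples to higher-dimensional conjectures of Haiman, in a paper that studies the alternating component of least degree \cite{E2}.

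By Stirling's formula,
\begin{equation}\label{stirling}
h_n/n!\asymp(2e)^n\,n^{-5/2},\qquad h_n^-\asymp(256/27)^n\,n^{-5/2}.
\end{equation}
Our main result is that the constants $2e$ and $256/27$ are both too small.

\begin{growth}
There is $\delta>0$ such that, for all sufficiently large $n$,
\[
\dim R(n,3)\ge(1+\delta)^n\,h_n,\qquad \dim R(n,3)^-\ge(1+\delta)^n\,h_n^- .
\]
\end{growth}

So no subexponential correction can repair \eqref{haiman}, and Tamari intervals can index only an exponentially small part of a basis.

The proof compares two statements about degrees. The first holds for any number $m\geq 2$ of sets of variables.

\begin{degrees}
Let $m\ge2$ and $0<\beta<1/m$. There is $\kappa>0$ with the following property for all sufficiently large $n$. If $V$ is $R(n,m)$ or $R(n,m)^-$, then the part of $V$ of degree at most $n^{1+\beta}$ in a given set of variables has dimension at most $\exp(-n^\kappa)\dim V$.
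\end{degrees}

The second identifies a space that the numbers \eqref{haiman} do count. Let $m=3$ and write $x_j,y_j,z_j$ for the three sets of variables. For $f\in A(3)^+$ define an operator $D_f$ on $A(n,3)$, and a vector space $Q_n$, by
\begin{equation}\label{Qdef}
D_fF:=e_1(f)F-\sum_{j=1}^n\frac{\partial}{\partial z_j}\bigl(f(j)F\bigr),\qquad
Q_n:=A(n,3)\Big/\sum_f D_fA(n,3).
\end{equation}
The space $Q_n$ is an $S_n$-module, bigraded by the degrees in $x$ and in $y$. The \emph{mean degree} of a finite-dimensional graded space is the average degree of the elements of a homogeneous basis.

\begin{deformation}\leavevmode
\begin{enumerate}
\item As a bigraded $S_n$-module, $Q_n$ is isomorphic to a quotient of $R(n,3)$.
\item One has $\dim Q_n=h_n$ and $\dim Q_n^-=h_n^-$.
\item The mean $y$-degrees of $Q_n$ and of $Q_n^-$ are $O(n^{5/4})$.
\end{enumerate}
\end{deformation}

Since $5/4<4/3$, these two statements show that $R(n,3)$ is larger than $Q_n$ by more than any power of $n$. A supermultiplicativity argument then makes the gap exponential.

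Several of our tools come from earlier work. The operators $E_l$ of Section 1 are Haiman's polarization operators \cite{H1,H3}, and we use $\mathfrak{sl}_2$ to compare graded pieces in the manner of Stanley \cite{S}. The new point there is to degenerate many polarization operators at once, so that they act on disjoint sets of variables. Bounding coinvariants from below by deformation, and the fusion argument of Section 3, follow Feigin and Loktev \cite{FL}. A different deformation of power sums by differential operators is studied in \cite{HT}. In Section 2 we use the ideal of the big diagonal of $(\CC^2)^n$. Its freeness over one set of variables is due to Haiman \cite{H2}, and its Hilbert series is known from work on affine Springer fibers and the nabla operator \cite{K,CM}. We reprove what we need by a reduction to codimension two, similar to that of \cite{GZ}. The counting uses Mayer's expansion over connected graphs, and is analogous to the dimensional reduction of Brydges and Imbrie \cite{BI}.

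\section{Degrees}

In this section $m\ge2$. We write $x_j:=x_1(j)$ for the first set of variables, and $z_1,\dots,z_n$ for any one of the other sets.

Let $H\subset A(n,m)$ be the space of \emph{harmonic} polynomials, that is, the common kernel of the differential operators $e_1(f)(\partial)$ with $f\in A(m)^+$. It is the orthogonal complement of $I$ for the apolar pairing, so $H\cong R(n,m)$ as a multigraded $S_n$-module. Since $R(n,m)$ maps onto $R(n,1)$, we have $\dim H\ge n!$. Since $\prod_j(T-x_i(j))\equiv T^n$ modulo $I$, the $n$-th power of each variable lies in $I$. Hence all exponents in a harmonic polynomial are less than $n$.

For $l\ge1$ put
\begin{equation}
E_l:=\sum_{j=1}^n x_j\,\partial_{z_j}^{\,l}.
\end{equation}
The commutator of $e_1(f)(\partial)$ with $E_l$ is $e_1(g)(\partial)$, where $g=z^l\,\partial f/\partial x\in A(m)^+$. So $E_l$ preserves $H$. It commutes with $S_n$, so it also preserves $H^-$.

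Partition $\{1,\dots,n\}$ into nonempty blocks $B_1,\dots,B_k$ and put
\begin{equation}
E_l':=\sum_{j\in B_l}x_j\,\partial_{z_j}^{\,l}\qquad(1\le l\le k).
\end{equation}
The \emph{block degree} of a monomial is the element of $\NN^{mk}$ that records its degree in each set of variables within each block.

\begin{lemma}\label{separate}
Let $V$ be $H$ or $H^-$. There is a subspace $W\subset A(n,m)$, graded by block degree, such that:
\begin{enumerate}
\item $W$ and $V$ have the same dimension in each $x$-degree;
\item every monomial that occurs in an element of $W$ occurs in an element of $V$;
\item $W$ is stable under $E_1',\dots,E_k'$, for every choice of the set $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\in B_r$, give weight $-r^2$ to $x_j$ and weight $-2r$ to each of $x_2(j),\dots,x_m(j)$. Order $\ZZ^{mk}$ by weight, breaking ties lexicographically. This total order is compatible with addition.

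For $F\ne0$ let $\ini F$ be its nonzero component of largest block degree. Let $W$ be the span of the $\ini F$ with $0\ne F\in V$. This is the associated graded space of $V$ for a filtration compatible with the $x$-degree, which gives (1) and (2).

For $j\in B_r$ the operator $x_j\partial_{z_j}^l$ raises the weight by
\[
-r^2+2rl=l^2-(l-r)^2 .
\]
This is largest exactly when $r=l$. Hence $E_l'(\ini F)$ is either zero or equal to $\ini(E_lF)$, and (3) follows.
\end{proof}

\begin{example}
Let $m=n=k=2$ and $B_r=\{r\}$. The two terms of $E_1$ have weights $1,0$, and those of $E_2$ have weights $3,4$. So $E_1'=x_1\partial_{z_1}$ and $E_2'=x_2\partial_{z_2}^2$. The space $H=\langle1,x_1-x_2,z_1-z_2\rangle$ gives $W=\langle1,x_1,z_1\rangle$.
\end{example}

\begin{lemma}\label{lefschetz}
Let $L\ge1$. Consider the polynomials that have $x$-degree $a$ and $z$-degree $c$ in the block $B_l$. If $c\ge l(a+L+n)$, then $(E_l')^L$ is injective on them.
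\end{lemma}

\begin{proof}
In two variables $x,z$, the monomials $x^az^c$ with a fixed value of $la+c$ form a finite string. The operator $x\partial_z^l$ sends each member to a nonzero multiple of the next one, and kills the last. It is therefore the raising operator of a locally finite action of $\mathfrak{sl}_2$, in which $x^az^c$ has weight $a-\lfloor c/l\rfloor$.

Take the tensor product of these actions over $j\in B_l$, with the trivial action on all other variables. Its raising operator is $E_l'$. The monomials in the statement have $\mathfrak{sl}_2$-weight at most $a-c/l+n\le-L$. The $L$-th power of the raising operator is injective on the sum of the weight spaces of weight at most $-L$.
\end{proof}

To apply this lemma in many blocks we need many large exponents. Fix $0<\beta<1/m$ and put
\begin{equation}
\eta:=\frac1m\Bigl(\frac1m-\beta\Bigr),\qquad L:=\lfloor n^{1+\beta}\rfloor+1 .
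\end{equation}
Call an exponent \emph{large} if it is at least $n^{1/m}$. Call a monomial \emph{thin} if its $x$-degree is less than $L$, all its exponents are less than $n$, and each of the other $m-1$ sets of variables has fewer than $\eta n$ large exponents.

\begin{lemma}\label{thin}
For sufficiently large $n$ there are at most $e^{-n}n!$ thin monomials, and none of them occurs in an alternating polynomial.
\end{lemma}

\begin{proof}
There are at most $\binom{L+n}{n}\le(3en^\beta)^n$ choices for the exponents of $x$. In each other set we choose the positions of the large exponents, then their values, and then the remaining exponents. This gives at most $2^n\,n^{\eta n}\,(2n^{1/m})^n$ choices. Since
\[
\beta+(m-1)(\eta+1/m)=1-\eta ,
\]
the total is at most $C^nn^{(1-\eta)n}$, where $C$ depends only on $m$. This proves the first claim.

The set of thin monomials is stable under $S_n$ and has fewer than $n!$ elements. A monomial that occurs in an alternating polynomial is fixed by no transposition, so its orbit has $n!$ elements. It is therefore not thin.
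\end{proof}

\begin{theorem}[Degrees]\label{thmdeg}
Let $m\ge2$ and $0<\beta<1/m$. There is $\kappa>0$ with the following property for all sufficiently large $n$. If $V$ is $R(n,m)$ or $R(n,m)^-$, then the part of $V$ of degree at most $n^{1+\beta}$ in a given set of variables has dimension at most $\exp(-n^\kappa)\dim V$.
\end{theorem}

\begin{proof}
We may assume that the given set is $x$, and replace $V$ by $H$ or $H^-$. Take $k:=\lfloor n^{\eta/2}\rfloor$ blocks, each of size at most $2n/k$. Let $W$ be as in Lemma \ref{separate}. We must bound the dimension of its part $W_{<L}$ of $x$-degree less than $L$.

Fix a set $z$ other than $x$. Given a block degree $d$, call a block \emph{heavy} if its $z$-degree is at least $\eta n^{1+1/m}/(2k)$. Let $W^z$ be the sum of the components $W_d\subset W_{<L}$ that have at least $\eta k/4$ heavy blocks. We claim that
\begin{equation}\label{amplify}
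2^{\eta k/4}\dim W^z\le\dim W .
\end{equation}

We have $L\sim n^{1+1/m-m\eta}$, $k^2\le n^\eta$ and $m\ge2$. Hence, for large $n$,
\[
\eta n^{1+1/m}/(2k)\ge k(2L+n).
\]
Let $W_d\subset W^z$, and let $T$ be any set of heavy blocks for $d$. The operator $E'_l$ changes degrees only in the block $B_l$. So Lemmas \ref{separate} and \ref{lefschetz} show that $\prod_{l\in T}(E_l')^L$ embeds $W_d$ in a component $W_{d'}$ of $W$. The pair $(d,T)$ can be recovered from $d'$, because $T$ is the set of blocks in which $d'$ has $x$-degree at least $L$. Summing over all pairs gives \eqref{amplify}.

Now suppose that a monomial has at least $\eta n$ large exponents in the set $z$. The blocks that contain fewer than $\eta n/(2k)$ of them account for fewer than $\eta n/2$ in all. The other blocks are heavy, and there are at least $(\eta n/2)/(2n/k)=\eta k/4$ of them. Thus a component of $W_{<L}$ that lies in no $W^z$ involves only thin monomials. By Lemma \ref{thin}, these components have total dimension at most $e^{-n}\dim V$ when $V=H$, and they vanish when $V=H^-$. Therefore
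\[
\dim W_{<L}\le\bigl(e^{-n}+(m-1)2^{-\eta k/4}\bigr)\dim V,
\]
and we may take $\kappa=\eta/3$.
\end{proof}

\section{Deformation}

In this section $m=3$. Put $P:=\CC[x_1,y_1,\dots,x_n,y_n]$ and $K:=\sum_fD_fA(n,3)$, so that $Q_n=P[z_1,\dots,z_n]/K$. In Hilbert series, $t$ marks the $x$-degree and $q$ marks the $y$-degree.

\begin{proposition}\label{quotient}
As a bigraded $S_n$-module, $Q_n$ is isomorphic to a quotient of $R(n,3)$.
\end{proposition}

\begin{proof}
Filter by the $z$-degree. If $f$ and $F$ are monomials, the top component of $D_fF$ is $e_1(f)F$. These products span $I$. So the associated graded space of $Q_n$ is a quotient of $R(n,3)$, compatibly with the bigrading and with $S_n$. Complete reducibility gives the result.
\end{proof}

We compute $Q_n$ by integrating out the variables $z_j$. Put $x_0=y_0=z_0=0$, so that $f(0)=0$ for $f\in A(3)^+$. For $0\le i,j\le n$ with $i\neq j$, put $I_{ij}:=(x_i-x_j,\,y_i-y_j)\subset P$.

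A \emph{$k$-cell} is an ordered partition $\tau=(B_0,\dots,B_k)$ of $\{0,\dots,n\}$ into nonempty blocks, with $0\in B_0$. We identify it with the cone
\[
\{z\in\RR^n:\ z_j=s_i\text{ for }j\in B_i,\quad 0=s_0<s_1<\dots<s_k\}.
\]
These cones partition $[0,\infty)^n$. For $1\le i\le k$, let $\tau/i$ be the face obtained by merging $B_{i-1}$ and $B_i$. Let $J_\tau\subset P$ be the intersection of the $I_{ij}$ over the pairs that lie in a common block of $\tau$. We define a complex by
\begin{equation}\label{complex}
C^k:=\bigoplus_{k\text{-cells }\tau}J_\tau,\qquad
(dg)_\tau:=\sum_{i=1}^k(-1)^ig_{\tau/i}\quad(g\in C^{k-1}).
\end{equation}
If each $J_\tau$ is replaced by $\CC$, this is the cellular complex for the compactly supported cohomology of $[0,\infty)^n$. The group $S_n$ acts on $C$ by permuting cells and variables. The $n$-cells are the $(\{0\},\{\sigma(1)\},\dots,\{\sigma(n)\})$ with $\sigma\in S_n$. We denote such a cell by $\sigma$ and put $\sigma(0)=0$. Note that $J_\sigma=P$.

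\begin{proposition}\label{integrate}
There is an isomorphism of bigraded $S_n$-modules $Q_n\cong H^n(C)\otimes\sgn$.
\end{proposition}

\begin{proof}
For a $k$-cell $\tau$ define a $P$-linear map $P[z]\to P$ by
\[
\langle F\rangle_\tau:=\int_\tau F\,e^{-z_1-\dots-z_n}\,ds_1\cdots ds_k .
\]
The restrictions of these maps to $\CC[z]$ are linearly independent. Indeed, suppose that a combination of the measures has all moments zero. Its Fourier transform is analytic near $\RR^n$ with zero Taylor series at the origin, so the combination is zero. The cells are disjoint, so all its coefficients vanish.

It follows that the map
\[
\Phi:P[z]\to C^n,\qquad \Phi(F)_\sigma:=\sgn(\sigma)\langle F\rangle_\sigma
\]
is onto. It preserves the bigrading and is equivariant up to the sign character. We will show that $\Phi(K)=dC^{n-1}$ and $\ker\Phi\subset K$.

We have $e^{-\sum z_i}D_fF=-\sum_j\partial_{z_j}\bigl(e^{-\sum z_i}f(j)F\bigr)$. Integrating the $j$-th term first in $z_j$ gives
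\begin{equation}\label{stokes}
\langle D_fF\rangle_\sigma=\sum_{i=1}^n
\Bigl\langle\bigl(f(\sigma(i))-f(\sigma(i-1))\bigr)F\Bigr\rangle_{\sigma/i}.
\end{equation}
On $\sigma/i$ we have $z_{\sigma(i)}=z_{\sigma(i-1)}$, so the $i$-th term lies in $J_{\sigma/i}$. Let $g_{\sigma/i}$ be this term multiplied by $(-1)^i\sgn(\sigma)$. It depends only on the cell $\sigma/i$, since exchanging $\sigma(i-1)$ and $\sigma(i)$ for $i\geq 2$ changes two signs. Thus $g\in C^{n-1}$ and $\Phi(D_fF)=dg$.

Conversely, let $\tau$ be an $(n-1)$-cell whose block of size two is $\{i,j\}$. Choose $F_0\in\CC[z]$ with integral $1$ on $\tau$ and $0$ on all other cells. Take $F=GF_0$ with $G\in P$, and take $f=x$ or $f=y$. Then $g$ is supported on $\tau$, where it equals $\pm(x_i-x_j)G$ or $\pm(y_i-y_j)G$. Such elements span $C^{n-1}$. Hence $\Phi(K)=dC^{n-1}$.

Finally put $K_0:=\sum_{l\ge1}D_{z^l}\CC[z]$. The argument of Proposition \ref{quotient} gives $\dim\CC[z]/K_0\le\dim R(n,1)=n!$. By \eqref{stokes}, $\Phi$ kills $K_0$, and it maps $\CC[z]$ onto $\CC^{n!}$. So $K_0$ is the kernel of $\Phi$ on $\CC[z]$, and $\ker\Phi=P\otimes K_0\subset K$.
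\end{proof}

The terms of $C$ are built from the ideals
\[
J_N:=\bigcap_{1\le i<j\le N}I_{ij},\qquad J_N^0:=\bigcap_{0\le i<j\le N}I_{ij}
\]
of $\CC[x_1,y_1,\dots,x_N,y_N]$, with $J_0=J_0^0=\CC$. Precisely,
\begin{equation}\label{factor}
J_\tau\cong J^0_{|B_0|-1}\otimes J_{|B_1|}\otimes\dots\otimes J_{|B_k|},\qquad
J_{N+1}\cong J_N^0\otimes\CC[x_{N+1},y_{N+1}].
\end{equation}
The second isomorphism uses the coordinates $x_i-x_{N+1}$ and $y_i-y_{N+1}$, and it is $S_N$-equivariant.

To describe $J_N$, fix distinct rational numbers $\theta_1,\dots,\theta_N\in[0,1)$. For $a\in\NN^N$ put $\xi_i:=a_i+\theta_i$, and call $\sum_ie^{\xi_i}$ the \emph{height} of $a$. Different exponents have different heights, because $e$ is transcendental. Call a pair $i<j$ \emph{close} if $|\xi_i-\xi_j|<1$, and put
\[
\Delta_a:=\prod_{i<j\text{ close}}(y_i-y_j).
\]
Regard elements of $J_N$ as polynomials in $x$ over $\CC[y]$. Let $J_{\le a}$ consist of those that have $x$-degree $|a|$ and involve only exponents of height at most that of $a$. Define $J_{<a}$ in the same way.

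\begin{proposition}\label{leading}
Taking the coefficient of $x^a$ gives an isomorphism $J_{\le a}/J_{<a}\cong\Delta_a\CC[y]$.
\end{proposition}

\begin{proof}
Let $F\in J_N$, and set $x_i=x_j$ and $y_i=y_j$. We find that the sum of the coefficients in $F$ of the monomials
\begin{equation}\label{string}
x^a(x_i/x_j)^r,\qquad r\in\ZZ,
\end{equation}
is divisible by $y_i-y_j$. If the pair is close, strict convexity shows that the exponents with $r\ne0$ are higher than $a$. So for $F\in J_{\le a}$ the coefficient of $x^a$ is divisible by $\Delta_a$.

We prove surjectivity first for $N\le3$. Number the indices so that $\xi_1<\dots<\xi_N$. If all pairs are close, take $\Delta_ax^a$. If exactly one pair $i<j$ is not close, take $\Delta_ax^a(1-x_i/x_j)$. Otherwise $N=3$, and the set of close pairs is $\{12\}$, $\{23\}$ or empty. In these cases take, respectively,
\[
\frac{x^a}{x_3}\det(1,y_i,x_i)_{i\le3},\qquad
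x^ax_1\det(1,y_i,x_i^{-1})_{i\le3},\qquad
\frac{x^a}{x_2x_3^2}\det(1,x_i,x_i^2)_{i\le3}.
\]
All these elements are polynomials, lie in $J_N$, and have coefficient $\pm\Delta_a$ at $x^a$. Except in the last case, their other exponents come from moving one unit from $j$ to $i$, where $\xi_j>\xi_i+1$. This lowers the height. In the last case the other exponents are lower by the rearrangement inequality, since $\xi_1<\xi_2-1<\xi_3-2$.

For general $N$, let $U\subset\operatorname{Spec}\CC[y]$ be the open set where no four coordinates are equal. At a closed point of $U$, group the indices according to the value of $y_i$. Multiply the elements just constructed for the groups, and multiply further by all $y_i-y_j$ with $i<j$ in different groups. The product lies in $J_{\le a}$. Its coefficient at $x^a$ is $\Delta_a$ times a function that does not vanish at the point. So there is an exact sequence of sheaves on $U$
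\[
0\to\widetilde J_{<a}\to\widetilde J_{\le a}\to\Delta_a\mathcal O_U\to0 .
\]

The complement of $U$ has codimension at least $3$. Hence $H^0(U,\mathcal O)=\CC[y]$ and $H^1(U,\mathcal O)=0$. By induction on the height, $H^1(U,\widetilde J_{<a})=0$, so $\Delta_a$ lifts to a section of $\widetilde J_{\le a}$ over $U$. This section is a polynomial in $x$ and $y$. It vanishes on a dense open part of each subspace $x_i=x_j$, $y_i=y_j$, so it belongs to $J_{\le a}$.
\end{proof}

\begin{corollary}\label{free}
The ideals $J_N$, $J_N^0$ and $J_\tau$ are free modules over the polynomial rings in their $y$ variables. Moreover,
\[
\Hilb J_N=(1-q)^{-N}\sum_{a\in\NN^N}t^{|a|}\,q^{\#\{i<j\,:\,a_i-a_j\in\{0,1\}\}}.
\]
\end{corollary}

\begin{proof}
For $J_N$, apply Proposition \ref{leading} with $\theta_1<\dots<\theta_N$. By \eqref{factor}, $J_N^0$ is a graded direct summand of a free module, so it is free. Then $J_\tau$ is free by \eqref{factor}.
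\end{proof}

\begin{proposition}\label{exact}
One has $H^k(C)=0$ for $k<n$.
\end{proposition}

\begin{proof}
Localize at a point of $(\CC^2)^n$ other than the origin. Let $M\ne\emptyset$ be the set of $j$ with $(x_j,y_j)\ne(0,0)$ at this point, and let $M'$ be its complement in $\{0,\dots,n\}$. The localization of $J_\tau$ depends only on the ordered partitions that $\tau$ induces on $M$ and on $M'$. Say that these have $b\ge1$ and $b'+1$ blocks, and filter the localized complex by $b+b'$.

The associated graded complex is a direct sum over pairs of induced partitions. Each summand is a fixed module tensored with the compactly supported cellular cochains of
\[
\{0\le s_1<\dots<s_b\}\times\{0<s'_1<\dots<s'_{b'}\}\cong[0,\infty)\times\RR^{b+b'-1}.
\]
This space has no compactly supported cohomology. Hence the cohomology of $C$ is supported at the origin.

Let $\mathfrak m\subset P$ be the ideal of the origin. By what we have just shown, $H^k(C)$ equals the local hypercohomology $\mathbb H^k_{\mathfrak m}(C)$. By Corollary \ref{free}, $y_1,\dots,y_n$ is a regular sequence on each $C^i$. So $H^j_{\mathfrak m}(C^i)=0$ for $j<n$, and therefore $\mathbb H^k_{\mathfrak m}(C)=0$ for $k<n$.
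\end{proof}

We now take the Euler characteristics of $C$ and of $C^{S_n}$. Propositions \ref{integrate} and \ref{exact}, together with \eqref{factor}, give
\begin{equation}\label{euler1}
\sum_{n\ge0}\Hilb Q_n\,\frac{(-u)^n}{n!}
=(1-q)(1-t)\,\frac{d}{du}\log\sum_{N\ge0}\Hilb J_N\,\frac{u^N}{N!},
\end{equation}
\begin{equation}\label{euler2}
\sum_{n\ge0}\Hilb Q_n^-\,u^n
=(1-q)(1-t)\,\frac{\sum_{n\geq 0}\Hilb J_{n+1}^{S_n}\,(-u)^n}{\sum_{n\geq 0}\Hilb J_n^{S_n}\,(-u)^n},
\end{equation}
where $Q_0=\CC$.

\begin{proposition}\label{countall}
The space $Q_n$ has dimension $h_n$ and mean $y$-degree $O(n^{5/4})$.
\end{proposition}

\begin{proof}
Call $a\in\NN^N$ \emph{compatible} with a simple graph $G$ on $\{1,\dots,N\}$ if $a_i-a_j\in\{0,1\}$ for every edge $i<j$. Let $|G|$ be the number of edges. Writing $q=1+(q-1)$ in Corollary \ref{free} gives
\[
\Hilb J_N=(1-q)^{-N}\sum_G(q-1)^{|G|}\sum_{a\text{ compatible}}t^{|a|}.
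\]
By the exponential formula, the logarithm in \eqref{euler1} keeps exactly the connected graphs. For connected $G$, let $\nu(G)$ be the finite number of compatible $a$ with $\min a_i=0$. Translating these by multiples of $(1,\dots,1)$ contributes a factor $1/(1-t^N)$. With $N=n+1$ we obtain
\begin{equation}\label{mayer}
\Hilb Q_n\big|_{t=1}=\frac1N\sum_{G\text{ connected}}\nu(G)\,(q-1)^{|G|-n}.
\end{equation}
At $q=1$ only trees contribute. There are $N^{N-2}$ of them, each with $\nu(G)=2^n$. So $\dim Q_n=2^nN^{N-3}=h_n$.

Only graphs with one cycle contribute to the derivative at $q=1$. The number of those whose cycle has length $k$ is $\frac12N(N-1)\cdots(N-k+1)N^{N-k-1}$. For such a graph, the differences along the cycle must have signed sum zero. This leaves $\binom kr$ choices on the cycle, where $r$ is its number of ascents. Hence
\[
\nu(G)\le2^{N-k}\binom{k}{\lfloor k/2\rfloor}\le 2^Nk^{-1/2}.
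\]
The mean $y$-degree is therefore at most
\[
N\sum_{k=3}^Nk^{-1/2}\prod_{i<k}\Bigl(1-\frac iN\Bigr)
\le N\sum_{k\ge3}k^{-1/2}e^{-k(k-1)/(2N)}=O(N^{5/4}).\qedhere
\]
\end{proof}

\begin{example}
Let $n=2$. There are three trees, each with $\nu=4$, and one triangle, with $\nu=3$. So \eqref{mayer} gives $3+q$. This agrees with the basis $1,\ x_1-x_2,\ y_1-y_2,\ z_1-z_2$ of $R(2,3)$.
\end{example}

For the alternating part we need the invariants in \eqref{euler2}. Take variables $w_s$ with $s\in\ZZ$, and write $(q)_r:=(1-q)\cdots(1-q^r)$. Put
\begin{equation}
\Omega:=\sum_d q^{\sum_s\left(d_s(d_s-1)+d_sd_{s+1}\right)}\prod_s\frac{(-w_s)^{d_s}}{(q)_{d_s}},
\end{equation}
where $d$ runs over the finitely supported functions $\ZZ\to\NN$. Let $T_s$ be the substitution $w_s\mapsto qw_s$.

\begin{lemma}\label{invariants}
After the specialization $w_s=ut^s$ for $s\ge0$ and $w_s=0$ for $s<0$, one has
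\[
\sum_n\Hilb J_n^{S_n}(-u)^n=\Omega,\qquad
\sum_n\Hilb J_{n+1}^{S_n}(-u)^n=\frac1{1-q}\sum_{r\ge0}t^r\,T_{r-1}T_r\Omega .
\]
\end{lemma}

\begin{proof}
Let $N$ be $n$ or $n+1$, and fix the $x$-degree. Put $\vartheta_i=1/2$ for $i\le n$ and $\vartheta_{n+1}=0$. The \emph{coarse height} $\sum_{i\le N}e^{a_i+\vartheta_i}$ is constant on $S_n$-orbits of exponents and distinguishes them. Filter $J_N^{S_n}$ by coarse height. Choose the $\theta_i$ within $1/4$ of the $\vartheta_i$, and so near to them that a larger coarse height implies a larger height.

Let $a$ be the exponent of least height in its orbit. Let $d_s$ be the number of $i\le n$ with $a_i=s$, and put $r=a_{n+1}$ if $N=n+1$. If $i,j\le n$ and $a_j=a_i+1$, then $\theta_j<\theta_i$, since otherwise exchanging $a_i$ and $a_j$ would lower the height. So the close pairs for $a$ are the pairs $i,j\le n$ with $|a_i-a_j|\le1$, and the pairs $i,n+1$ with $a_i\in\{r-1,r\}$.

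An element of the graded piece for this orbit is determined by the coefficient $g$ of $x^a$. This coefficient is invariant under the stabilizer $\prod_sS_{d_s}$ of $a$. It is also divisible by $\Delta_a$. To see this, take a close pair and consider the monomials \eqref{string}. All of them other than $x^a$ have larger coarse height, unless $i,j\le n$ and $|a_i-a_j|=1$. In that case there is one more term to consider, and $g+(i\,j)g\equiv2g$ vanishes modulo $y_i-y_j$.

Conversely, let $g$ be a multiple of $\Delta_a$ that is invariant under the stabilizer. By Proposition \ref{leading} it is the coefficient of $x^a$ in an element of $J_{\le a}$. This element involves no other exponent of the orbit of $a$, and none from a higher orbit. Its symmetrization realizes a nonzero multiple of $g$.

The stabilizer acts on $\Delta_a$ by the sign character. So the graded piece is $\Delta_a$ times the polynomials in $y$ that alternate under the stabilizer. Its Hilbert series in $q$ is
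\[
q^{\deg\Delta_a}(1-q)^{n-N}\prod_s\frac{q^{\binom{d_s}2}}{(q)_{d_s}} .
\]
Here $\deg\Delta_a=\sum_s\bigl(\binom{d_s}2+d_sd_{s+1}\bigr)$, plus $d_{r-1}+d_r$ if $N=n+1$. Summing over the orbits proves both formulas.
\end{proof}

\begin{proposition}\label{countalt}
The space $Q_n^-$ has dimension $h_n^-$ and mean $y$-degree $O(n^{5/4})$.
\end{proposition}

\begin{proof}
For $v=\sum_sv_s\zeta^s\in\NN[\zeta,\zeta^{-1}]$ put $T^v:=\prod_sT_s^{v_s}$ and $Y[v]:=T^v\Omega/\Omega$. Put also $\lambda:=\zeta^{-1}+2+\zeta$. Comparing coefficients gives $T_s\Omega-\Omega=w_sT_{s-1}T_s^2T_{s+1}\Omega$. Hence
\begin{equation}\label{recursion}
Y[\zeta^s]=1+w_sY[\zeta^s\lambda],\qquad Y[v+v']=Y[v]\cdot T^vY[v'].
\end{equation}
By induction on the degree in $w$, each homogeneous part of $Y[v]$ is a polynomial in $q$ and finitely many $w_s$. We may therefore set all $w_s$ equal to $u$, and we denote this by a bar.

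By \eqref{euler2} and Lemma \ref{invariants}, the series $\sum_n\Hilb Q_n^-\,u^n$ is the specialization, as in that lemma, of $(1-t)\sum_{r\ge0}t^r\,Y[\zeta^r(1+\zeta^{-1})]$. Multiplying $v$ by $\zeta^r$ shifts all indices in $Y[v]$ by $r$. So a monomial $w_{s_1}\cdots w_{s_n}$ of $Y[1+\zeta^{-1}]$ contributes
\[
u^n(1-t)\sum_{r\ge r_0}t^{(n+1)r+s_1+\dots+s_n},\qquad r_0=\max(0,-s_1,\dots,-s_n).
\]
This tends to $u^n/(n+1)$ as $t\to1$. Thus
\begin{equation}\label{altseries}
(n+1)\Hilb Q_n^-\big|_{t=1}=[u^n]\,\overline Y[1+\zeta^{-1}].
\end{equation}

Put $q=e^\varepsilon$, $\partial_s:=w_s\,\partial/\partial w_s$ and $\partial[v]:=\sum_sv_s\partial_s$. Since $\log Y[\zeta^s]=(T_s-1)\log\Omega$, the coefficients of $\log\Omega$ have at most simple poles at $q=1$. Write $\log\Omega=\varepsilon^{-1}F_0+F_1+O(\varepsilon)$. Then
\[
\log Y[v]=\partial[v]F_0+\varepsilon\bigl(\partial[v]F_1+\tfrac12\partial[v]^2F_0\bigr)+O(\varepsilon^2).
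\]
Only finitely many monomials of each degree in $\log\Omega$ involve a given $w_s$, since they all occur in $\log Y[\zeta^s]$. Using shift invariance, we can therefore define power series $X$, $\phi$, $g_s$ in $u$ by
\[
\log X=\overline{\partial_sF_0},\qquad \phi=\overline{\partial_sF_1},\qquad
g_{s-s'}=\overline{\partial_s\partial_{s'}F_0}.
\]
Put $g:=\sum_sg_s\zeta^s$, and let $\CT$ denote the constant term in $\zeta$. We obtain
\begin{equation}\label{firstorder}
\overline Y[v]=X^{v(1)}\Bigl(1+\varepsilon\,v(1)\phi+\frac\varepsilon2\CT\bigl(v(\zeta)v(\zeta^{-1})g\bigr)+O(\varepsilon^2)\Bigr).
\end{equation}

At $\varepsilon=0$, \eqref{recursion} gives $X=1+uX^4$. By \eqref{altseries} and Lagrange inversion,
\[
(n+1)\dim Q_n^-=[u^n]X^2=\frac1{2n+1}\binom{4n+2}{n}=(n+1)h_n^- .
\]

For the mean degree put $\rho:=1-1/X$, so that $u=\rho(1-\rho)^3$. By \eqref{recursion}, each of the derivations $\partial=\partial_{s'}$ and $\partial=\partial/\partial\varepsilon$ satisfies
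\[
\partial\log Y[\zeta^s]=\bigl(1-Y[\zeta^s]^{-1}\bigr)\,\partial\log\bigl(w_sY[\zeta^s\lambda]\bigr).
\]
Setting $\varepsilon=0$ and applying the bar, we get respectively
\[
g=\rho(1+\lambda g),\qquad
\phi+\tfrac12\CT g=\rho\bigl(4\phi+\tfrac12\CT\lambda^2g\bigr).
\]
Let $Z:=\CT\,(1-\rho\lambda)^{-1}=(1-4\rho)^{-1/2}$. The first equation gives
\[
\CT g=\rho Z,\qquad \CT\lambda g=Z-1,\qquad \rho\CT\lambda^2g=Z-1-2\rho .
\]
The second then gives $2(1-4\rho)\phi=(1-\rho)Z-1-2\rho$. Since $(1+\zeta^{-1})(1+\zeta)=\lambda$, formula \eqref{firstorder} shows that the coefficient of $\varepsilon$ in $\overline Y[1+\zeta^{-1}]$ is
\[
X^2\Bigl(2\phi+\frac{Z-1}2\Bigr)=\frac{3X^2\bigl((1-2\rho)Z-1\bigr)}{2(1-4\rho)}
=\frac{3}{(1-\rho)^2(1-4\rho)}\sum_{k\ge2}\binom{2k-2}{k}\rho^k .
\]
For any power series $\Psi$ in $\rho$, Lagrange inversion gives $[u^n]\Psi=[\rho^n]\,\Psi\cdot(1-4\rho)(1-\rho)^{-3n-1}$. So the sum of the $y$-degrees of a homogeneous basis of $Q_n^-$ is
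\begin{equation}\label{moment}
\frac3{n+1}\sum_{k=2}^n\binom{2k-2}{k}\binom{4n+2-k}{n-k}.
\end{equation}
Finally, $\binom{2k-2}{k}\le4^kk^{-1/2}$ and
\[
\binom{4n+2-k}{n-k}\Big/\binom{4n+2}{n}
=\prod_{i=0}^{k-1}\frac{n-i}{4n+2-i}
\le\prod_{i=0}^{k-1}\frac14\Bigl(1-\frac{3i}{4n}\Bigr).
\]
Hence the mean $y$-degree is at most
\[
3(2n+1)\sum_{k\ge2}k^{-1/2}e^{-3k(k-1)/(8n)}=O(n^{5/4}).\qedhere
\]
\end{proof}

\begin{example}
For $n=3$ and $n=4$, formula \eqref{moment} gives $12$ and $117$. By \cite{BP}, the $GL_3$-characters of $R(3,3)^-$ and $R(4,3)^-$ are $s_3+s_{11}$ and $s_6+s_{41}+s_{31}+s_{111}$. Their dimensions are $13=h_3^-$ and $68=h_4^-$, and their sums of $y$-degrees are indeed $36/3=12$ and $351/3=117$.
\end{example}

\begin{theorem}[Deformation]\label{thmdef}\leavevmode
\begin{enumerate}
\item As a bigraded $S_n$-module, $Q_n$ is isomorphic to a quotient of $R(n,3)$.
\item One has $\dim Q_n=h_n$ and $\dim Q_n^-=h_n^-$.
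\item The mean $y$-degrees of $Q_n$ and of $Q_n^-$ are $O(n^{5/4})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Combine Propositions \ref{quotient}, \ref{countall} and \ref{countalt}.
\end{proof}

\section{Growth}

It remains to pass from one large value of $n$ to all large values. We use the fusion argument of \cite{FL}.

\begin{proposition}\label{fusion}
For all positive integers $a,b,m$,
\begin{align*}
\dim R(a+b,m)&\ge\binom{a+b}{a}\dim R(a,m)\,\dim R(b,m),\\
\dim R(a+b,m)^-&\ge\dim R(a,m)^-\,\dim R(b,m)^- .
\end{align*}
\end{proposition}

\begin{proof}
Put $n=a+b$ and fix $0\ne w\in\CC^m$. Consider the finite subscheme $\operatorname{Spec}R(a,m)\times\operatorname{Spec}R(b,m)$ of $(\CC^m)^n$, and translate its last $b$ points by $w$. The $\binom na$ images of this scheme under $S_n$ have distinct supports. So the coordinate ring of their union is
\[
A(n,m)/I'\cong\operatorname{Ind}_{S_a\times S_b}^{S_n}\bigl(R(a,m)\otimes R(b,m)\bigr),
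\]
where $I'$ is the ideal of the union. It contains $e_1(f)-bf(w)$ for every $f\in A(m)^+$. Hence the ideal of top-degree forms of $I'$ contains $I$. The induced module is therefore isomorphic to a quotient of $R(n,m)$. Taking dimensions, and then multiplicities of the sign character, gives the two inequalities.
\end{proof}

\begin{theorem}[Growth]\label{thmgrowth}
There is $\delta>0$ such that, for all sufficiently large $n$,
\[
\dim R(n,3)\ge(1+\delta)^n\,h_n,\qquad \dim R(n,3)^-\ge(1+\delta)^n\,h_n^- .
\]
\end{theorem}

\begin{proof}
We treat the two cases together. Let $(r_n,v_n,\mu)$ be
\[
\bigl(\dim R(n,3)/n!,\ h_n/n!,\ 2e\bigr)\qquad\text{or}\qquad
\bigl(\dim R(n,3)^-,\ h_n^-,\ 256/27\bigr).
\]
By Theorem \ref{thmdef}(3) and Markov's inequality, for large $n$ at least half of $Q_n$, and at least half of $Q_n^-$, lies in $y$-degree at most $n^{13/10}$. By Theorem \ref{thmdef}(1) and (2), the parts of $R(n,3)$ and $R(n,3)^-$ in these degrees have dimensions at least $h_n/2$ and $h_n^-/2$.

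Apply Theorem \ref{thmdeg} with $m=3$ and $\beta=3/10$. For some $\kappa>0$ and all large $n$ we get
\[
r_n\ge\tfrac12\exp(n^\kappa)\,v_n .
\]
By \eqref{stirling}, $v_n\asymp\mu^nn^{-5/2}$. So there is $n_0$ with $r_{n_0}>\mu^{n_0}$. Put $\mu':=r_{n_0}^{1/n_0}>\mu$.

Proposition \ref{fusion} says that $r_{a+b}\ge r_ar_b$, and $r_1=1$. Hence
\[
r_n\ge r_{n_0}^{\lfloor n/n_0\rfloor}\ge(\mu')^{\,n-n_0}
\]
for every $n$. Any $\delta>0$ with $(1+\delta)\mu<\mu'$ in both cases has the required property.
\end{proof}

\begin{remark}
By Proposition \ref{fusion} and Fekete's lemma, the limit
\[
\gamma_m:=\lim_{n\to\infty}\bigl(\dim R(n,m)/n!\bigr)^{1/n}
\]
exists in $[1,\infty]$. The known formulas give $\gamma_1=1$ and $\gamma_2=e$, and Theorem \ref{thmgrowth} gives $\gamma_3>2e$. The proof is effective, but the value of $\delta$ that it gives is extremely small. We do not determine $\gamma_3$, nor the least $n$ for which $\dim R(n,3)>h_n$.
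\end{remark}

\begin{thebibliography}{99}

\bibitem{BP} F.~Bergeron, L.-F.~Pr\'eville-Ratelle, \emph{Higher trivariate diagonal harmonics via generalized Tamari posets}, J. Comb. \textbf{3} (2012), 317--341.

\bibitem{BCP} M.~Bousquet-M\'elou, G.~Chapuy, L.-F.~Pr\'eville-Ratelle, \emph{The representation of the symmetric group on $m$-Tamari intervals}, Adv. Math. \textbf{247} (2013), 309--342.

\bibitem{BI} D.~Brydges, J.~Imbrie, \emph{Branched polymers and dimensional reduction}, Ann. of Math. \textbf{158} (2003), 1019--1039.

\bibitem{CM} E.~Carlsson, A.~Mellit, \emph{A combinatorial formula for the nabla operator}, arXiv:2012.01627.

\bibitem{C} F.~Chapoton, \emph{Sur le nombre d'intervalles dans les treillis de Tamari}, S\'em. Lothar. Combin. \textbf{55} (2006), Art. B55f.

\bibitem{St} H.~Chau, S.~Daugherty, S.~Grate, M.~Haiman, J.~C.~Mart\'inez Mori, A.~Pun, \emph{The stable Tamari lattice}, arXiv:2610.39257.

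\bibitem{E1} E.~Ercan, \emph{Multivariate diagonal harmonics: character polynomials and proofs of two conjectures of Bergeron}, arXiv:2611.00629.

\bibitem{E2} E.~Ercan, \emph{Counterexamples to Haiman's conjectures in every dimension greater than two}, arXiv:2611.41207.

\bibitem{FL} B.~Feigin, S.~Loktev, \emph{Multi-dimensional Weyl modules and symmetric functions}, Comm. Math. Phys. \textbf{251} (2004), 427--445.

\bibitem{GZ} V.~Guillemin, C.~Zara, \emph{1-skeleta, Betti numbers, and equivariant cohomology}, Duke Math. J. \textbf{107} (2001), 283--349.

\bibitem{H1} M.~Haiman, \emph{Conjectures on the quotient ring by diagonal invariants}, J. Algebraic Combin. \textbf{3} (1994), 17--76.

\bibitem{H2} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001), 941--1006.

\bibitem{H3} M.~Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. \textbf{149} (2002), 371--407.

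\bibitem{HT} F.~Hivert, N.~Thi\'ery, \emph{Deformation of symmetric functions and the rational Steenrod algebra}, in Invariant theory in all characteristics, CRM Proc. Lecture Notes \textbf{35}, Amer. Math. Soc., 2004, 91--125.

\bibitem{K} O.~Kivinen, \emph{Unramified affine Springer fibers and isospectral Hilbert schemes}, Selecta Math. \textbf{26} (2020); arXiv:1808.02278.

\bibitem{L} S.~Loktev, \emph{Weight multiplicity polynomials of multi-variable Weyl modules}, Mosc. Math. J. \textbf{10} (2010), 215--229.

\bibitem{S} R.~Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980), 168--184.

\bibitem{V} F.~Vaccarino, \emph{The ring of multisymmetric functions}, arXiv:math/0205233; revised version in Ann. Inst. Fourier \textbf{55} (2005), 717--731.

\bibitem{W} H.~Weyl, \emph{The classical groups}, Princeton University Press, Princeton, 1946.

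\end{thebibliography}

\end{document}
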